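\documentclass{article}
\usepackage{parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\tO{\widetilde{O}}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title{Computing Eigenvalues of Sparse Symmetric Matrices Faster than Matrix Multiplication using Exact Stochastic Probing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Finding the eigenvalues of a large sparse symmetric matrix is a basic task in electronic structure theory, vibration analysis and the study of networks. In finite precision, however, the best bound we know of for the whole spectrum, and even for the median eigenvalue, is the dense bound $\tO(n^\omega)$. We show that sparsity does help. For an $n\times n$ symmetric matrix with $m\ge n$ nonzero entries, our randomized algorithm computes any $k$ consecutive eigenvalues in $\tO(mn+kn\,m^{(\omega-2)/(\omega-1)})$ bit operations. The dependence on the accuracy is polylogarithmic, and nothing is assumed about gaps or multiplicities. For $m=\tO(n)$, the whole spectrum costs $O(n^{2.272})$ and the eigenvalue of any given index costs $\tO(n^2)$. The algorithm combines Chebyshev interpolation with random sign probes, as in stochastic trace estimation, but it removes the variance of the probes. After a tiny perturbation, the inverse of the matrix has rank one modulo the integers, so logarithmically many probes determine it exactly. The same method gives the determinant, and any $m$ entries of the inverse, of a general sparse matrix in $\tO(mn)$ bit operations.
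\end{abstract}

\section{Introduction}

Let $A\in\R^{n\times n}$ be symmetric, with $\|A\|\le1$, at most $m\ge n$ nonzero entries, and eigenvalues $\lambda_1\le\dots\le\lambda_n$. We study the cost of finding numbers $\widetilde\lambda_i$ with
\begin{equation}\label{eq:goal}
|\widetilde\lambda_i-\lambda_i|\le\eps,
\end{equation}
either for all $i$ or for a given range of indices. Cost is counted in bit operations and should be polylogarithmic in $1/\eps$.

Both versions occur in practice. The energy levels of a tight-binding Hamiltonian and the frequencies of a finite element model are the spectra of sparse matrices. The band gap of a material is the difference of two eigenvalues with prescribed indices, deep inside the spectrum. Neighboring eigenvalues there can be $1/n$ apart or much closer, so high accuracy is part of the problem.

In exact arithmetic, the Lanczos method reduces a matrix with simple spectrum to tridiagonal form in $O(mn)$ operations. In finite precision it loses orthogonality \cite{paige}, and full reorthogonalization takes cubic time. Dense methods solve \eqref{eq:goal} in $\tO(n^\omega)$ bit operations \cite{bgks,sobczyk}, where $\omega$ is the exponent of matrix multiplication, but they make no use of sparsity. For linear systems, the analogous $n^\omega$ barrier was broken by Peng and Vempala \cite{pv}. Our goal is to break it for the symmetric eigenvalue problem.

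\subsection{Contributions}

We give a randomized algorithm that solves \eqref{eq:goal} for any $k$ consecutive indices using
\[
\tO\Big(mn+k\,n\,m^{\frac{\omega-2}{\omega-1}}\Big)
\]
bit operations (Theorem~\ref{thm:eig}). This has two consequences.
\begin{itemize}
\item The whole spectrum can be computed polynomially faster than $n^\omega$ whenever $m\le n^{\omega-1-c}$ for a constant $c>0$. For $m=\tO(n)$ the exponent is $2+\frac{\omega-2}{\omega-1}$. This is less than $\omega$ for every $\omega>2$, and less than $2.272$ for $\omega=2.372$.
\item The eigenvalue of any given index costs $\tO(mn)$, which matches Lanczos in exact arithmetic. For $m=\tO(n)$, any $n^{0.72}$ consecutive eigenvalues cost $\tO(n^2)$ in total.
\end{itemize}
The same bounds hold for singular values. We also compute the determinant and any $m$ entries of the inverse of a general, possibly non-symmetric, matrix in $\tO(mn)$ bit operations, with polylogarithmic dependence on its condition number (Theorem~\ref{thm:probe}).

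We follow Han, Malioutov, Avron and Shin \cite{hmas} in using Chebyshev interpolation, and our probes resemble theirs. To estimate $\tr f(A)$, they replace $f$ by a Chebyshev interpolant and average the quadratic forms $v^\top f(A)v$ over random sign vectors $v$. When $f$ is a step function, this counts eigenvalues, and counting leads to bisection. Two things prevent high accuracy. A sharp step needs a polynomial of degree $\poly(1/\eps)$, and an exact count can need on the order of $n$ probes.

The first difficulty has a standard remedy. We interpolate in the shift of a resolvent instead of in the spectral variable, which leaves polylogarithmically many sparse inverses. The main point is the second difficulty. We round each matrix to a randomly perturbed integer matrix $B$, scaled so that the entries of $B^{-1}$ are tiny. They are then determined by their values modulo $1$, and modulo $1$ the matrix $B^{-1}$ has rank one. A matrix of rank one can be recovered from probes with no error at all. For example,
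\[
B=\begin{pmatrix}5&2\\2&7\end{pmatrix},\quad v=\begin{pmatrix}1\\1\end{pmatrix}
\quad\text{give}\quad B^{-1}v=\frac1{31}\begin{pmatrix}5\\3\end{pmatrix},\quad v^\top B^{-1}v=\frac8{31}.
\]
The inverse of $8$ modulo $31$ is $4$, and indeed
\[
31\,B^{-1}=\begin{pmatrix}7&-2\\-2&5\end{pmatrix}\equiv4\begin{pmatrix}5\\3\end{pmatrix}\begin{pmatrix}5&3\end{pmatrix}\pmod{31}.
\]
From such a factorization, a single rectangular matrix product extracts an $s\times s$ sketch of the inverse. Polylogarithmically many sketches then reveal $s$ eigenvalues at once.

\subsection{Related Work}

For dense matrices, Demmel, Dumitriu and Holtz \cite{ddh} related stable linear algebra to fast matrix multiplication. Banks et al.\ \cite{bgks} gave a diagonalization algorithm with $\tO(n^\omega)$ bit complexity, and Sobczyk \cite{sobczyk} gave a deterministic one for Hermitian eigenvalues. Musco et al.\ \cite{mnsuw} showed that high-accuracy spectral sums are at least as hard as triangle detection, which is evidence that $n^\omega$ is the right answer for dense inputs.

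Methods based on polynomials in $A$ exploit sparsity, but their cost is polynomial in $1/\eps$ or in an inverse gap. They include block Krylov methods for the top eigenvalues \cite{mm}, stochastic eigenvalue counts \cite{dps}, spectral sums \cite{hmas}, and spectral density estimation \cite{bkm,mmsuw}. Faster determinant approximation is known for graph Laplacians; see Li and Yang \cite{ly}. Exact black-box methods \cite{kv,eggsv} must handle numbers with about $n$ bits. We know of no earlier bound polynomially below $n^\omega$ for \eqref{eq:goal} on general sparse symmetric matrices, even for the single index $i=\lfloor n/2\rfloor$.

For one sparse linear system with polynomial condition number, Peng and Vempala \cite{pv} went below $n^\omega$, and Nie \cite{nie} improved their bound to $\tO(n^2m^{(\omega-2)/(\omega-1)})$. This is the bound we obtain for the whole spectrum, by a different method. Kelner \cite{kelner} recently reached $\tO(mn)$ for one system. He perturbs the matrix so that it becomes the identity modulo a power of two, and then applies Dixon's lifting \cite{dixon}. That device is essential here and is not ours. We cite the preprint from memory, so we prove the form we need in Lemma~\ref{lem:lift}. A solver alone can locate the eigenvalue nearest to a given point, but it does not give the index of that eigenvalue, and $n$ separate solves cost $\tO(mn^2)$.

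Several other ingredients have a history. Reading a determinant from the denominators of a random solve goes back to Pan \cite{pan} and Abbott, Bronstein and Mulders \cite{abm}. Eberly, Giesbrecht and Villard \cite{egv} used random perturbations to control the invariant factors of an integer matrix. Representing an inverse by outer products modulo the determinant is the idea of Storjohann's outer product adjoint formula \cite{storjohann}. Our treatment of large primes is a simple case of Ekedahl's sieve \cite{ekedahl}. Extracting eigenvalues from a sketched spectral projector is the principle of contour integral eigensolvers \cite{ss,polizzi}.

What is new here is a perturbation that keeps matrix-vector products fast while making sign probes exact, the fast extraction of a large sketch from those probes, and the resulting bounds for eigenvalues.

\subsection{Organization}

Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:main} describes and analyzes the probing algorithm for a sparse inverse. Section~\ref{sec:app} applies it to spectral projectors, eigenvalues and singular values. The results are theoretical, and we report no experiments.

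\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|$ for the spectral norm and assume $n\ge2$. Input entries are given in binary fixed point, and our algorithms read only their leading bits. The accuracy $\eps$ and the failure probability $\zeta$ lie in $(0,1/2)$. The notation $\tO$ hides factors polynomial in $\log(n/(\eps\zeta))$, and also in $\log\kappa$ and $\log(1/\gamma)$ when these parameters appear. The symbol $\omega$ denotes any constant in $(2,3]$ that exceeds the exponent of matrix multiplication; one may take $\omega=2.372$ \cite{alman}. Multiplication, division and the extended gcd of $b$-bit integers take $b\cdot\mathrm{polylog}(b)$ bit operations.

\subsection{Chebyshev Interpolation and the Sign Function}

We use the following classical bound; see \cite{trefethen} and \cite[Theorem 1]{hmas}.

\begin{theorem}\label{thm:cheb}
Let $g$ be analytic, with $|g|\le U$, in the region bounded by the ellipse with foci $\pm1$ whose semi-axes sum to $\rho>1$. Then the degree $D$ interpolant of $g$ at the nodes $\cos\frac{\pi(j+1/2)}{D+1}$, $0\le j\le D$, differs from $g$ on $[-1,1]$ by at most $4U/((\rho-1)\rho^D)$.
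\end{theorem}

It yields a short rational approximation of the sign function.

\begin{lemma}\label{lem:sign}
Given $\gamma,\eta\in(0,1/2)$, one can compute in time $\mathrm{polylog}(1/(\gamma\eta))$ a list of $O(\log^2(1/(\gamma\eta)))$ pairs of dyadic numbers $w_j$ and $y_j>0$, with $|w_j|,\,y_j,\,1/y_j\le\poly(1/(\gamma\eta))$, such that
\[
\Big|\sign(x)-\sum_jw_j\frac{x}{x^2+y_j^2}\Big|\le\eta\qquad\text{whenever }\gamma\le|x|\le4 .
\]
\end{lemma}

\begin{proof}
We have $\sign(x)=\frac2\pi\int_0^\infty g_x(y)\,dy$, where
\[
g_x(y)=\frac{x}{x^2+y^2}=\frac12\Big(\frac1{x+iy}+\frac1{x-iy}\Big).
\]
Discard the range below the largest power of two that is at most $\eta\gamma/4$, and the range above the smallest power of two that is at least $16/\eta$. Each of these changes the result by at most $\eta/4$. What remains is a union of $O(\log(1/(\gamma\eta)))$ panels $[a,2a]$.

On one panel, put $y=a(3+u)/2$. In the ellipse with $\rho=2$ we have $|\mathrm{Re}\,u|\le5/4$, so $|x\pm iy|\ge\mathrm{Re}\,y\ge7a/8$ and $|g_x|\le8/(7a)$. By Theorem~\ref{thm:cheb}, replacing $g_x$ by its interpolant changes the integral over the panel by at most $5\cdot2^{-D}$. A degree $D=O(\log(1/(\gamma\eta)))$ makes the total of these errors at most $\eta/4$.

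The integral of the interpolant is a combination of the values of $g_x$ at the nodes. Its weights are those of Fej\'er's rule: they are explicit, positive, independent of $x$, and sum to $a$. Finally, round the nodes and weights to $O(\log(1/(\gamma\eta)))$ bits. This costs at most a further $\eta/4$, because $g_x$ and $g_x'$ are bounded by $\poly(1/(\gamma\eta))$ on the panels.
\end{proof}

\subsection{Random Sign Sketches}

Call $S\in\{0,\pm1\}^{\ell\times n}$ a \emph{fast sketch} if it can be applied to a vector of $b$-bit integers in $\tO((n+\ell)b)$ bit operations. If $S$ is a fast sketch, so is the block diagonal matrix $S\oplus S$. We use the subsampled randomized Hadamard transform \cite{ac,tropp11}.

\begin{lemma}\label{lem:sketch}
For $s\le n$, one can sample a fast sketch $S$ whose number of rows is a power of two $\ell=\Theta(s\log^2(n/\zeta))$, $\ell\ge s$, with the following property. For any fixed $U\in\R^{n\times k}$ with $k\le s$ orthonormal columns, with probability at least $1-\zeta$ the matrix $G=SU/\sqrt\ell$ satisfies $\frac12I\preceq G^\top G\preceq\frac32I$.
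\end{lemma}

\begin{proof}
Let $n'\in[n,2n)$ be a power of two. Let $H$ consist of the first $n$ columns of the $\pm1$ Walsh--Hadamard matrix of order $n'$, each multiplied by an independent random sign. Let $S$ consist of $\ell$ independent uniformly random rows of $H$. The fast Walsh--Hadamard transform shows that $S$ is fast.

By Hoeffding's inequality, with probability at least $1-\zeta/2$ every entry of $HU$ has square at most $2\ln(4n'k/\zeta)$. The rows $z$ of $HU$ then satisfy $\|z\|^2=O(s\log(n/\zeta))$, and the average of $zz^\top$ over all $n'$ rows is $I$. The matrix Chernoff bound \cite[Theorem 1.1]{tropp12} gives the claim.
\end{proof}

\subsection{Exact Solves and Dense Eigenvalues}

The next lemma is Dixon's lifting \cite{dixon} for a matrix that is trivial to invert modulo two, as in Kelner's solver \cite{kelner}.

\begin{lemma}\label{lem:lift}
Let $B\in\Z^{n\times n}$ satisfy $B\equiv I\pmod 2$ and $\log\|B\|=\tO(1)$. Suppose that $B$ can be applied to a $0/1$ vector in $\tO(m)$ bit operations. Then for $v\in\{\pm1\}^n$, the entries of $B^{-1}v$ can be computed exactly, as reduced fractions, in $\tO(mn)$ bit operations.
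\end{lemma}

\begin{proof}
The determinant of $B$ is odd. By Cramer's rule, each entry of $B^{-1}v$ has an odd denominator, and its numerator and denominator are at most $H=\sqrt n\,\|B\|^n$ in absolute value. Choose $K=\tO(n)$ with $2^K>2H^2$.

Put $r_0=v$. For $0\le j<K$, let $d_j\in\{0,1\}^n$ be $r_j$ reduced modulo $2$, and let $r_{j+1}=(r_j-Bd_j)/2$. This is an integer vector, and $\|r_j\|_\infty\le\|B\|_\infty$ by induction. Hence every step costs $\tO(m)$.

Since $v-B\sum_{j<K}2^jd_j=2^Kr_K$, the vector $\sum_{j<K}2^jd_j$ is $B^{-1}v$ modulo $2^K$. A fraction with the above bounds is determined by this residue, and fast rational reconstruction \cite{wp} finds it in $\tO(K)$ bit operations. Doing so for all entries costs $\tO(n^2)$.
\end{proof}

We apply a dense eigensolver to the sketches.

\begin{theorem}[\cite{bgks,sobczyk}]\label{thm:dense}
The eigenvalues of a symmetric $\ell\times\ell$ matrix of norm at most $4$ can be computed in sorted order, each to within $\eps$ and with probability at least $1-\zeta$, in $\ell^\omega\,\mathrm{polylog}(\ell/(\eps\zeta))$ bit operations.
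\end{theorem}

\section{Probing a Sparse Inverse}\label{sec:main}

\subsection{Algorithm Description}

In this section $M\in\R^{n\times n}$ is any matrix with at most $m\ge n$ nonzero entries such that $\|M\|\le\kappa$ and $\|M^{-1}\|\le\kappa$. For an integer $L$, define
\begin{equation}\label{eq:params}
\Lambda=L+\lceil\log_2\kappa\rceil+1,\qquad P=400\,n^3\Lambda,\qquad r=\lceil\log_2(100\,n(\Lambda+3))\rceil,
\end{equation}
and let $R$ be the smallest power of two that is at least $200\,nP^2$. We take the smallest positive $L$ for which
\begin{equation}\label{eq:L}
2^L\ge16\,n^2\kappa^2R/\eps .
\end{equation}
Since $R=O(n^7\Lambda^2)$, we have $L=O(\log(n\kappa/\eps))$.

{\bf Algorithm~\ref{alg:probe}} replaces $M$ by an integer matrix $B\approx2^{L+1}M$ and applies $B^{-1}$ and $B^{-\top}$ to $r$ sign vectors. The diagonal of $V^\top B^{-1}V$ consists of Hutchinson's estimates \cite{hutchinson} of $\tr B^{-1}$. We do not average these numbers. We use their numerators and denominators.

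\begin{algorithm}[ht]
\caption{Exact probing of a perturbed inverse}\label{alg:probe}
\begin{algorithmic}
\STATE {\bfseries Input:} matrix $M$, bound $\kappa$ and accuracy $\eps$
\STATE $N\leftarrow$ an integer matrix within $1$ of $2^LM$ in every entry, and zero where $M$ is zero
\STATE Draw $t_{1-n},\dots,t_{n-1}$ independently and uniformly from $\{0,\dots,R-1\}$
\STATE $T\leftarrow$ the Toeplitz matrix $(t_{i-j})$, and $B\leftarrow I+2(N+T)$
\STATE Draw $V\in\{\pm1\}^{n\times r}$ uniformly
\STATE Compute $B^{-1}V$ and $B^{-\top}V$ exactly by Lemma~\ref{lem:lift}
\STATE $q\leftarrow$ the least common multiple of the denominators of their entries
\STATE $X\leftarrow qB^{-1}V$, \ $Y\leftarrow qB^{-\top}V$, \ $C\leftarrow V^\top X$
\STATE Find $Z\in\{0,\dots,q-1\}^{r\times r}$ with $\sum_{a,b}Z_{ab}C_{ab}\equiv1\pmod q$, or report failure
\STATE {\bfseries Output:} $q,X,Y,Z$
\end{algorithmic}
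\end{algorithm}

\subsection{Analysis}

The algorithm leads to the following guarantee.

\begin{theorem}\label{thm:probe}
Let $M$ be as above. With probability at least $1-\zeta$, one can compute each of the following, with additive error at most $\eps$ in every number:
\begin{itemize}
\item[(a)] $\log|\det M|$, together with the exact sign of $\det M$, in $\tO(mn)$ bit operations;
\item[(b)] any $e$ prescribed entries of $M^{-1}$, in $\tO(mn+en)$ bit operations;
\item[(c)] all entries of $SM^{-1}S^\top$, for a fast sketch $S$ with $\ell$ rows, in $\tO(mn+n\ell^{\omega-1}+\ell^\omega)$ bit operations.
\end{itemize}
\end{theorem}

The proof uses three lemmas. The first says that the perturbation makes $B$ generic modulo all primes at once. By \eqref{eq:params} and \eqref{eq:L},
\[
\|N\|\le2^L\kappa+n\le2^\Lambda,\qquad\|T\|\le nR\le2^\Lambda,\qquad\|B\|\le2^{\Lambda+3}.
\]

\begin{lemma}\label{lem:corank}
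With probability at least $0.72$, the matrix $B$ has rank at least $n-1$ modulo every prime.
\end{lemma}

\begin{proof}
Call a prime $p$ \emph{bad} if the kernel of $B$ over $\F_p$ has dimension at least two. The prime $2$ is never bad.

\emph{Odd primes $p\le P$.} Suppose first that the $t_i$ are uniform modulo $p$. Fix a nonzero $x\in\F_p^n$, and let $j$ be the least index with $x_j\ne0$. Then $(Tx)_i$ is $x_jt_{i-j}$ plus a combination of variables with smaller indices. So $Tx$, and hence $Bx$, is uniform on $\F_p^n$. The expected number of nonzero kernel vectors is therefore below $1$. A bad prime has at least $p^2-1$ of them, so $p$ is bad with probability at most $1/(p^2-1)$.

The true distribution of the $t_i$ modulo $p$ is within total variation distance $2np/R$ of uniform. Thus some odd $p\le P$ is bad with probability at most
\[
\sum_{j\ge1}\frac1{(2j+1)^2-1}+\frac{2nP^2}{R}\le\frac14+\frac1{100}.
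\]

\emph{Primes $p>P$.} Write $T=T'+t_0I$. Let $\chi$ be the characteristic polynomial of $N+T'$, and let $\Delta\in\Z$ be its discriminant. The discriminant is homogeneous of degree $n(n-1)$ in the entries of the matrix. So, as a polynomial in the $t_i$ with $i\ne0$, the part of $\Delta$ of degree $n(n-1)$ is the discriminant for $T'$ alone. This part is nonzero, because the adjacency matrix of a path is Toeplitz, has zero diagonal, and has distinct eigenvalues. By the Schwartz--Zippel lemma, $\Pr[\Delta=0]\le n^2/R\le1/100$.

Fix $T'$ with $\Delta\neq0$. The roots of $\chi$ have modulus at most $2^{\Lambda+1}$, so $|\Delta|\le2^{(\Lambda+2)n^2}$. Hence $\Delta$ has at most $2\Lambda n^2$ prime factors.

If $p$ is bad, then $-t_0-\frac12$ is a multiple root of $\chi$ over $\F_p$. This forces $p\mid\Delta$, and it confines $t_0$ to at most $n$ residue classes modulo $p$. For a fixed $p>P$, the latter has probability at most $n(1/p+1/R)\le2n/P$. So some $p>P$ is bad with conditional probability at most $4\Lambda n^3/P=1/100$.

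The failure probabilities sum to at most $0.28$.
\end{proof}

The second lemma shows that the probes determine the inverse modulo $1$.

\begin{lemma}\label{lem:exact}
{\bf Algorithm~\ref{alg:probe}} uses $\tO(mn)$ bit operations. With probability at least $0.7$ it does not report failure, and
\begin{equation}\label{eq:factor}
q=|\det B|,\qquad qB^{-1}\equiv XZ^\top Y^\top\pmod q .
\end{equation}
\end{lemma}

\begin{proof}
The matrices $B$ and $B^\top$ are each the sum of a sparse matrix and a Toeplitz matrix. Fast polynomial multiplication applies them to a $0/1$ vector in $\tO(m)$ bit operations, so the $2r$ solves cost $\tO(mn)$. The integer $q$ always divides $\det B$ and thus has $\tO(n)$ bits. The remaining steps are $\tO(n)$ arithmetic and gcd operations on integers of this length.

Put $q_*=|\det B|$ and $J=q_*B^{-1}$, which is the adjugate of $B$ up to sign. Assume the conclusion of Lemma~\ref{lem:corank}, and let $p$ be a prime factor of $q_*$. Then $p$ is odd and $B$ has rank exactly $n-1$ modulo $p$. Hence $J\equiv\alpha\beta^\top\pmod p$ for some nonzero $\alpha,\beta\in\F_p^n$.

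A random sign vector is orthogonal to a fixed nonzero vector of $\F_p^n$ with probability at most $1/2$. So $V^\top JV\equiv(V^\top\alpha)(V^\top\beta)^\top$ vanishes modulo $p$ with probability at most $2\cdot2^{-r}$. The number $q_*$ has at most $n(\Lambda+3)$ prime factors. Therefore, except with probability $0.02$, no prime divides both $q_*$ and all entries of $V^\top JV$.

In that event, the least common denominator of $V^\top B^{-1}V=V^\top JV/q_*$ is $q_*$. This denominator divides $q$, and $q$ divides $q_*$, so $q=q_*$. Consequently $X=JV$, $Y=J^\top V$ and $C=V^\top JV$, and the extended Euclidean algorithm finds $Z$.

By Jacobi's theorem on the minors of the adjugate, every $2\times2$ minor of $J$ is divisible by $q$. Let $v_a$ be the $a$-th column of $V$ and $e_i$ the $i$-th coordinate vector. The Cauchy--Binet formula gives
\[
C_{ab}J_{ij}-X_{ib}Y_{ja}=\det\Big(\begin{pmatrix}v_a&e_i\end{pmatrix}^{\!\top}J\begin{pmatrix}v_b&e_j\end{pmatrix}\Big)\equiv0\pmod q .
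\]
Multiplying by $Z_{ab}$ and summing over $a$ and $b$ proves \eqref{eq:factor}.
\end{proof}

Evaluating \eqref{eq:factor} directly costs $\tO(n)$ per entry. The third lemma is faster for a block of entries, because it computes only their leading bits.

\begin{lemma}\label{lem:frac}
Let $q<2^h$ with $h=\tO(n)$, let $F,F'\in\{0,\dots,q-1\}^{\ell\times r}$, and let $b=\tO(1)$. The entries of $FF'^\top/q$ can be computed modulo $1$, to within $2^{-b}$, in $\tO(n\ell^{\omega-1}+\ell^\omega)$ bit operations.
\end{lemma}

\begin{proof}
Write $F_{ia}=\sum_{u<h}f_{i,(a,u)}2^u$ in binary. With $\{\cdot\}$ denoting the fractional part,
\[
\frac{(FF'^\top)_{ij}}q\equiv\sum_{a\le r}\ \sum_{u<h}f_{i,(a,u)}\Big\{\frac{2^uF'_{ja}}q\Big\}\pmod1 .
\]
Truncate each fractional part to $b'=b+\lceil\log_2(rh)\rceil$ bits. This changes the sum by at most $2^{-b}$. For fixed $j$ and $a$, the truncated numbers are windows in the first $h+b'$ binary digits of $F'_{ja}/q$, so one division yields all of them. These divisions cost $\tO(\ell n)$ in total.

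The truncated sums form the product of an $\ell\times rh$ matrix and an $rh\times\ell$ matrix, both with $\tO(1)$-bit entries. We compute it exactly by $\lceil rh/\ell\rceil$ square matrix products.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:probe}]
Let $M'=2^{-L-1}B$. Since $\|B-2^{L+1}M\|\le1+2n+2nR\le4nR$, inequality \eqref{eq:L} gives $\|M'-M\|\le\eps/(8n\kappa^2)$. Standard perturbation bounds now show that $\det M'$ and $\det M$ have the same sign and that
\[
\|M'^{-1}\|\le2\kappa,\qquad\|M'^{-1}-M^{-1}\|\le\frac\eps{4n},\qquad\big|\log|\det M'|-\log|\det M|\big|\le\frac\eps4 .
\]
The rows of a fast sketch have norm at most $\sqrt n$. So in all three parts it suffices to compute the corresponding quantities for $M'$ to within $\eps/2$. Run {\bf Algorithm~\ref{alg:probe}} and suppose that \eqref{eq:factor} holds.

For (a), we have $\log|\det M'|=\log q-n(L+1)\log2$. Also $\det B\equiv1+2\tr(N+T)\pmod4$. Since $q$ is odd, exactly one of $\pm q$ satisfies this congruence, which gives the sign.

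For (b) and (c), note that $\|B^{-1}\|\le\kappa2^{-L}\le1/(4n)$. Hence all entries of $B^{-1}$ and of $SB^{-1}S^\top$ lie in $[-\frac14,\frac14]$. A number in this interval is recovered, with no further loss, from its value modulo $1$ known to within less than $1/4$.

For (b), formula \eqref{eq:factor} gives an entry of $B^{-1}$ modulo $1$ in $\tO(n)$ bit operations. For (c), compute $F=SXZ^\top$ and $F'=SY$ modulo $q$, at a cost of $\tO((n+\ell)n)$. As $S$ is an integer matrix, \eqref{eq:factor} implies
\[
SB^{-1}S^\top\equiv FF'^\top/q\pmod1 .
\]
Apply Lemma~\ref{lem:frac} with $2^{-b}\le2^{-L-2}\eps$. In both cases, multiply the result by $2^{L+1}$.

A single run is thus accurate in all outputs with probability at least $0.7$. We make $O(\log(1/\zeta))$ independent runs, let a failed run output zeros, and return the median of each output. With probability at least $1-\zeta$ a majority of the runs are accurate, and then so is every median.
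\end{proof}

\section{Applications}\label{sec:app}

We return to a symmetric matrix $A$ with $\|A\|\le1$ and at most $m\ge n$ nonzero entries. We first count eigenvalues, then compute all eigenvalues in an interval that contains few of them, and finally combine the two procedures.

\subsection{Spectral Projectors and Eigenvalue Counts}

Let $\nu(t)$ be the number of eigenvalues of $A$ below $t$. Call $t\in[-3,3]$ \emph{$\gamma$-separated} if its distance from the spectrum of $A$ is at least $\gamma$.

\begin{theorem}\label{thm:proj}
Let $t$ be $\gamma$-separated, and let $\Phi$ be either $\sign(A-tI)$ or $|A-tI|$. Parts (b) and (c) of Theorem~\ref{thm:probe} hold with $\Phi$ in place of $M^{-1}$. In particular, $\nu(t)$ can be computed exactly, with probability at least $1-\zeta$, in $\tO(mn)$ bit operations.
\end{theorem}

\begin{proof}
Put $A_t=A-tI$, and apply Lemma~\ref{lem:sign} with $\eta=\eps/(8n)$. With $Q_j=(A_t^2+y_j^2I)^{-1}$, we obtain
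\[
\Big\|\sign(A_t)-\sum_jw_jA_tQ_j\Big\|\le\eta,\qquad
\Big\|\,|A_t|-\sum_jw_j\big(I-y_j^2Q_j\big)\Big\|\le4\eta .
\]
The second bound is the first multiplied by $A_t$. The matrices $A_tQ_j$ and $y_jQ_j$ are blocks of a sparse inverse:
\[
M_j=\begin{pmatrix}A_t&y_jI\\y_jI&-A_t\end{pmatrix},\qquad
M_j^{-1}=\begin{pmatrix}A_tQ_j&y_jQ_j\\y_jQ_j&-A_tQ_j\end{pmatrix}.
\]
The matrix $M_j$ has $O(m)$ nonzero entries, $\|M_j\|\le4+y_j$, and $\|M_j^{-1}\|\le1/y_j$. So Theorem~\ref{thm:probe} applies to it with $\kappa=\poly(n/(\gamma\eps))$.

We invoke that theorem for each of the $\tO(1)$ indices $j$, with accuracy $\eps/(2\sum_j|w_j|(1+y_j))$ and with $\zeta$ divided among the calls. For part (c) we use the sketch $S\oplus S$, and we compute $SS^\top$ directly within the same time bound. In each output entry, the error of the rational approximation is at most $4n\eta=\eps/2$, and the error from the calls is at most $\eps/2$.

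Finally, $\nu(t)=(n-\tr\sign(A_t))/2$. We compute the $n$ diagonal entries of $\sign(A_t)$ to within $1/(4n)$ and round.
\end{proof}

The projector onto the eigenvalues below $t$ is $(I-\sign(A_t))/2$. So the theorem also gives the entries of this projector on the sparsity pattern of $A$ in $\tO(mn)$ bit operations.

\subsection{Eigenvalues in a Slice}

Let $a<b$ be $\gamma$-separated, and let $\Pi$ be the spectral projector of $A$ for the interval $[a,b]$. Then
\begin{align}
2\Pi&=\sign(A-aI)-\sign(A-bI),\label{eq:pi0}\\
2(A+2I)\Pi&=|A-aI|+(a+2)\sign(A-aI)-|A-bI|-(b+2)\sign(A-bI).\label{eq:pi1}
\end{align}
{\bf Algorithm~\ref{alg:slice}} sketches these two matrices and solves a small dense problem. It uses a truncation of the binomial series for $x^{-1/2}$,
\[
p(x)=\sum_{j=0}^{D}4^{-j}\binom{2j}{j}(1-x)^j,\qquad D=\lceil\log_2(72/\eps)\rceil .
\]
The coefficients lie in $[0,1]$, so $|p(x)-x^{-1/2}|\le2^{-D}$ on $[\frac12,\frac32]$.

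\begin{algorithm}[ht]
\caption{Eigenvalues in a slice}\label{alg:slice}
\begin{algorithmic}
\STATE {\bfseries Input:} $A$, $\gamma$-separated points $a<b$, and integers $k'=\nu(b)-\nu(a)$ and $s$ with $1\le k'\le s\le n$
\STATE Draw the sketch $S$ of Lemma~\ref{lem:sketch}, and set $\eta\leftarrow c\,\eps/D^3$ for a small absolute constant $c$
\STATE Using \eqref{eq:pi0}, \eqref{eq:pi1} and Theorem~\ref{thm:proj}, compute symmetric dyadic matrices $\widetilde W_0,\widetilde W_1$ within $\eta$, in norm, of $W_0=S\Pi S^\top/\ell$ and $W_1=S(A+2I)\Pi S^\top/\ell$
\STATE $\widetilde W\leftarrow p(\widetilde W_0)\,\widetilde W_1\,p(\widetilde W_0)$
\STATE Compute the $k'$ largest eigenvalues of $\widetilde W$ to within $\eps/2$ by Theorem~\ref{thm:dense}
\STATE {\bfseries Output:} these numbers minus $2$, in increasing order
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:slice}
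With probability at least $1-\zeta$, {\bf Algorithm~\ref{alg:slice}} returns $\lambda_{\nu(a)+1},\dots,\lambda_{\nu(b)}$, each to within $\eps$. It uses $\tO(mn+ns^{\omega-1})$ bit operations.
\end{theorem}

\begin{proof}
Divide $\zeta$ among the constantly many randomized steps, and assume that they succeed. Write $\Pi=UU^\top$ and $(A+2I)\Pi=U\Theta U^\top$. Here $U$ has $k'$ orthonormal columns, and $\Theta$ is the diagonal matrix of the numbers $\lambda_i+2\in[1,3]$ for the eigenvalues in the slice. With $G=SU/\sqrt\ell$ we have $W_0=GG^\top$ and $W_1=G\Theta G^\top$. By Lemma~\ref{lem:sketch}, the spectrum of $G^\top G$ lies in $[\frac12,\frac32]$.

The matrix $Q=G(G^\top G)^{-1/2}$ has orthonormal columns. So the eigenvalues of $Q\Theta Q^\top$ are those of $\Theta$, together with zeros. Put $Q'=p(GG^\top)G=G\,p(G^\top G)$. Then $\|Q'-Q\|\le2\cdot2^{-D}$, and
\[
W:=p(W_0)W_1p(W_0)=Q'\Theta Q'^\top\quad\text{satisfies}\quad\|W-Q\Theta Q^\top\|\le18\cdot2^{-D}\le\eps/4 .
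\]

Next, $\|I-W_0\|\le1$, so $\|p(W_0)\|\le D+1$ and
\[
\|p(\widetilde W_0)-p(W_0)\|\le\sum_{j\le D}j(1+\eta)^{j-1}\eta\le3D^2\eta .
\]
As $\|W_1\|\le9/2$, it follows that $\|\widetilde W-W\|=O(D^3\eta)$, which is at most $\eps/4$ for small $c$. By Weyl's inequality, the $k'$ largest eigenvalues of $\widetilde W$ are within $\eps/2$ of those of $\Theta$, in sorted order. Also $\|\widetilde W\|\le4$, so Theorem~\ref{thm:dense} applies. This proves the accuracy claim.

For the running time, recall that $\ell=\tO(s)$ and $s\le n$. The four calls to Theorem~\ref{thm:proj}, with entrywise accuracy $\Theta(\eta)$, cost $\tO(mn+ns^{\omega-1})$. The matrix $\widetilde W$ is computed exactly by $O(D)$ matrix products on $\tO(1)$-bit numbers. These products and the dense eigensolver cost $\tO(s^\omega)$.
\end{proof}

\subsection{The Whole Spectrum}

{\bf Algorithm~\ref{alg:eig}} bisects along a randomly shifted grid. It stops when an interval contains few eigenvalues, or when the interval is so short that its eigenvalues need not be told apart. The second case handles clusters and multiplicities.

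\begin{algorithm}[ht]
\caption{Consecutive eigenvalues of a sparse symmetric matrix}\label{alg:eig}
\begin{algorithmic}
\STATE {\bfseries Input:} $A$, a set $\mathcal I$ of $k$ consecutive indices, $\eps$ and $\zeta$
\STATE $s\leftarrow\min\{n,\lceil m^{1/(\omega-1)}\rceil\}$
\STATE $h\leftarrow$ the largest power of two at most $\eps$; \ $\gamma\leftarrow$ the largest power of two at most $h\zeta/(4n)$
\STATE Draw $\tau$ uniformly from $\{0,\gamma,2\gamma,\dots,h-\gamma\}$, and put $[-2+\tau,\,2+\tau]$ in a queue
\WHILE{the queue is not empty}
\STATE Remove an interval $[a,b]$, and compute $\nu(a)$ and $\nu(b)$ by Theorem~\ref{thm:proj}
\STATE $\mathcal J\leftarrow\{\nu(a)+1,\dots,\nu(b)\}$
\IF{$\mathcal J\cap\mathcal I=\emptyset$}
\STATE Discard the interval
\ELSIF{$b-a=h$}
\STATE $\widetilde\lambda_i\leftarrow a$ for all $i\in\mathcal J$
\ELSIF{$|\mathcal J|\le s$}
\STATE $(\widetilde\lambda_i)_{i\in\mathcal J}\leftarrow$ output of {\bf Algorithm~\ref{alg:slice}} on $[a,b]$
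\ELSE
\STATE Put the two halves of $[a,b]$ in the queue
\ENDIF
\ENDWHILE
\STATE {\bfseries Output:} $(\widetilde\lambda_i)_{i\in\mathcal I}$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:eig}
Let $A\in\R^{n\times n}$ be symmetric, with $\|A\|\le1$ and at most $m\ge n$ nonzero entries. Let $\mathcal I$ be a set of $k$ consecutive indices. With probability at least $1-\zeta$, {\bf Algorithm~\ref{alg:eig}} returns numbers with $|\widetilde\lambda_i-\lambda_i|\le\eps$ for all $i\in\mathcal I$, using
\[
\Big(mn+k\,n\,m^{\frac{\omega-2}{\omega-1}}\Big)\,\mathrm{polylog}\Big(\frac n{\eps\zeta}\Big)
\]
bit operations. In particular, if $m\le n^{\omega-1}$, all $n$ eigenvalues are computed in $\tO(n^2m^{(\omega-2)/(\omega-1)})$ bit operations.
\end{theorem}

\begin{proof}
All endpoints lie in $[-3,3]$ and on the grid $\tau+h\Z$. A fixed eigenvalue is at distance less than $\gamma$ from this grid for at most two of the $h/\gamma$ values of $\tau$. Hence, except with probability $2n\gamma/h\le\zeta/2$, every endpoint is $\gamma$-separated. Assume that this is so.

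Suppose that all subroutine calls succeed. Each eigenvalue with index in $\mathcal I$ ends in an interval that either has length $h\le\eps$ or is passed to {\bf Algorithm~\ref{alg:slice}}. In both cases it is returned to within $\eps$.

At any one depth of the bisection, the intervals that are split have disjoint index sets $\mathcal J$. Each of these sets consists of more than $s$ consecutive indices and meets $\mathcal I$. All but two of them are therefore contained in $\mathcal I$, so there are at most $k/s+2$ of them. The depth is at most $\log_2(4/h)$. Hence the number of intervals processed is at most
\[
K=1+2(k/s+2)\log_2(4/h)=\tO(1+k/s).
\]

Each interval makes at most three subroutine calls. We give each call fresh randomness and failure probability $\zeta/(6K)$, and we stop if more than $K$ intervals are processed. The total failure probability is then at most $\zeta$.

Since $s^{\omega-1}=O(m)$, Theorems~\ref{thm:proj} and~\ref{thm:slice} bound the cost of each interval by $\tO(mn)$. The total is $\tO(mn(1+k/s))$. If $s=n$, this is $\tO(mn)$. Otherwise $s\ge m^{1/(\omega-1)}$, and $mnk/s\le kn\,m^{(\omega-2)/(\omega-1)}$.
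\end{proof}

\subsection{Singular Values}

\begin{corollary}
Let $M\in\R^{n_1\times n_2}$ satisfy $\|M\|\le1$ and have at most $m\ge n$ nonzero entries, where $n=n_1+n_2$. Any $k$ consecutive singular values of $M$ can be computed to within $\eps$, with probability at least $1-\zeta$, in $\tO(mn+kn\,m^{(\omega-2)/(\omega-1)})$ bit operations.
\end{corollary}

\begin{proof}
The singular values of $M$ are the $\min\{n_1,n_2\}$ largest eigenvalues of $\left(\begin{smallmatrix}0&M\\M^\top&0\end{smallmatrix}\right)$. Apply Theorem~\ref{thm:eig} to this matrix.
\end{proof}

\section{Conclusion}

The spectrum of a sufficiently sparse symmetric matrix can be computed to high accuracy faster than two dense matrices of the same size can be multiplied, provided that the exponent of matrix multiplication exceeds two. The method has analogues of the two parts of stochastic Chebyshev trace estimation, namely function approximation and sign probes, and it uses integer arithmetic to make the probes exact.

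For a single eigenvalue, an eigenvalue count, or a determinant, we reach $\tO(mn)$ bit operations. We do not reach this bound for the whole spectrum, and whether that is possible remains open. We also leave open the computation of a full eigenbasis, and of the spectrum of a non-symmetric sparse matrix, in less than $n^\omega$ time.

\end{document}
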